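\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{fullpage,lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=4pt}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
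\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\geo}{\mathrm{geo}}

\title[Overconvergence and twisted $L$-functions]{Overconvergence and the rationality of twisted $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a converse to the rationality theorem for $L$-functions of overconvergent $F$-isocrystals. Let $U$ be a convergent subobject or quotient of an overconvergent $F$-isocrystal on a smooth variety over a finite field. Then $U$ is overconvergent if and only if its $L$-function is rational after every overconvergent twist. Otherwise some twist satisfies no algebraic differential equation. There is no restriction on the dimension, the rank, the ramification, or the monodromy group. We also show that the ambient overconvergent object is needed. Every smooth affine variety of positive dimension carries a rank-one convergent $F$-isocrystal that is not overconvergent, although all of its powers have rational $L$-functions after every pullback and every overconvergent twist.
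\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
A smooth variety over a finite field has two categories of $p$-adic coefficients, the convergent and the overconvergent $F$-isocrystals. Overconvergent objects have finite-dimensional cohomology and a trace formula, so their $L$-functions are rational \cite{ELS93,Ked06}. Convergent objects cannot be avoided, because the steps of the slope filtration of an overconvergent object are in general only convergent. One would therefore like to recognize the overconvergent objects among the convergent ones.

One proposed test is restriction to curves \cite[Conjecture~5.17]{Ked22a}. Grubb--Kedlaya--Upton \cite{GKU22} justify it under a tameness hypothesis. The uniform local models of Belvotagi \cite{Bel26} are designed to replace that hypothesis by a conductor bound. Here we study a test that uses only Frobenius eigenvalues at closed points. If $U$ is overconvergent, then $L(U\otimes N,t)$ is rational for every overconvergent $N$. Does this property force $U$ to be overconvergent?

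Theorem~\ref{thm:A} answers yes for subobjects and quotients of overconvergent objects, and in particular for the steps of slope filtrations. Theorem~\ref{thm:B} gives the same conclusion for the determinant of any subquotient. Theorem~\ref{thm:C} answers no for general convergent objects, already in rank one. It shows in particular that the hypothesis of the cut-by-curves conjecture cannot be weakened to the rationality of all twisted $L$-functions on curves. We make no claim about that conjecture itself, and the proofs do not use the estimates of \cite{Bel26}.

The $L$-functions of pure slope parts were introduced by Dwork \cite{Dwo73}, who conjectured that they are $p$-adic meromorphic. Wan proved this, including for twists by overconvergent objects \cite{Wan99,Wan00}. He had earlier shown that meromorphy fails for general convergent objects \cite{Wan96}. Dwork's functions are expected to be transcendental, and they are described as such in the introduction of \cite{Wan99}. The closest antecedent of Theorem~\ref{thm:A} known to us is Coleman's treatment of the universal elliptic curve \cite[Appendix~I]{Col97}. We take from it the idea of showing that the coefficients lie in no fixed number field. In higher rank the difficulty is that the irrational contributions of different points could cancel. We exclude this cancellation by the choice of the twist.

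\subsection{Setup and notation}
Let $X$ be a smooth connected variety over $\F_q$, of characteristic $p$. All $F$-isocrystals have coefficients in $\Qb_p$, and $\Qb$ is the algebraic closure of $\Q$ in $\Qb_p$. The valuation $v$ satisfies $v(p)=1$. Restriction from overconvergent to convergent $F$-isocrystals is fully faithful, and we regard the former as a full subcategory of the latter. For $c\in\Qb_p^\times$, the \emph{constant twist} $U(c)$ multiplies the Frobenius at a point of $X(\F_{q^m})$ by $c^m$.

For $y\in X(\F_{q^m})$, write $t_U(y)$ for the trace of $\Frob_y$ on the fiber of $U$. We call $m$ the \emph{level} of $y$, and put
\[
 L(U,t)=\exp\Bigl(\sum_{m\ge1}\frac{t^m}{m}\sum_{y\in X(\F_{q^m})}t_U(y)\Bigr).
\]
A power series is \emph{differentially algebraic} if it satisfies a nontrivial polynomial differential equation over $\Qb_p(t)$. If $U$ has constant Newton polygon, $U_{\min}$ denotes the first step of its slope filtration.

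We use the following standard facts, for which see \cite[Sections~3--5]{Ked22a}. Newton polygons rise under specialization and take finitely many values on $X$. Unit-root convergent objects correspond to $p$-adic representations of the fundamental group. Overconvergent subobjects of an overconvergent object extend from a dense open subset of $X$. Finite \'etale pushforward preserves overconvergence.

\subsection{Main results}
\begin{maintheorem}[Converse to rationality]\label{thm:A}
Let $U$ be a convergent subobject or quotient of an overconvergent $F$-isocrystal on $X$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $U$ is overconvergent.
\item $L(U\otimes N,t)$ is rational for every overconvergent $N$ on $X$.
\item $L(U\otimes N,t)$ is differentially algebraic for every overconvergent $N$ on $X$.
\item For every overconvergent $N$ on $X$, the coefficients of $L(U\otimes N,t)$ lie in a finitely generated extension of $\Q$, which may depend on $N$.
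\end{enumerate}
\end{maintheorem}

No functional equation and no bound on degrees is assumed. For a unit-root $U$ on a curve, condition (a) says that the associated representation has finite local monodromy \cite{Tsu98}.

A general subquotient can satisfy (b) without satisfying (a). For instance, the graded object of a slope filtration has the same $L$-functions as the filtered object. The determinant is still controlled.

\begin{maintheorem}[Determinants of subquotients]\label{thm:B}
Let $U$ be a convergent subquotient of an overconvergent $F$-isocrystal on $X$. If $U$ satisfies \textup{(b)}, \textup{(c)}, or \textup{(d)}, then $\det U$ is overconvergent. In particular, Theorem~\ref{thm:A} holds for all subquotients of rank one.
\end{maintheorem}

The consequence for Dwork's pure slope $L$-functions is Corollary~\ref{cor:dwork}. Without an ambient overconvergent object, the converse fails.

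\begin{maintheorem}[Rationality without overconvergence]\label{thm:C}
Let $X$ be affine of positive dimension. There is a rank-one unit-root convergent $F$-isocrystal $\LL$ on $X$, with coefficients in $\Q_p$, such that:
\begin{enumerate}
\item no power $\LL^{\otimes k}$ with $k\ne0$ is overconvergent;
\item for every morphism $g:Y\to X$ of smooth varieties, every overconvergent $N$ on $Y$, and every $k\in\Z$, the series $L(g^*\LL^{\otimes k}\otimes N,t)$ is rational.
\end{enumerate}
\end{maintheorem}

\subsection{Strategy of proof}
Theorems~\ref{thm:A} and~\ref{thm:B} are proved in three steps.
\begin{enumerate}
\item D'Addezio's theorem on minimal slopes expresses $t_U(y)$ as a sum of weights of the overconvergent monodromy group. This sum is evaluated at a representative of the Frobenius class selected by $v$; see Section~\ref{sec:traces}.
\item A finite-monodromy twist restricts the sum over $y$ to \emph{marked} points. Their Frobenius eigenvalues have the whole Weyl group as Galois group, and fixed Galois elements act through prescribed conjugacy classes; see Section~\ref{sec:marked}. Forcing large Galois groups by local conditions is a familiar method; compare \cite{PR03,JKZ13}. Here the markings also keep the simple factors of the monodromy group apart.
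\item We project onto the reflection representation of one simple factor. Only boundedly many conjugacy classes of that factor then contribute. A further twist of bounded complexity turns the remaining sum into a sum of squared absolute values; see Section~\ref{sec:cancel}.
\end{enumerate}
For Theorem~\ref{thm:C}, we regard finitely many twisted $L$-functions as a map between Banach spaces, with the Frobenius of $\LL$ as the variable. As in \cite{Wan96}, the freedom comes from terms of very high degree. Section~\ref{sec:deform} shows that the derivative of this map has finite-dimensional cokernel. In Section~\ref{sec:assembly} we use this to impose countably many rationality conditions in succession.

\section{Traces on convergent subquotients}\label{sec:traces}
We recall the results used from the literature, and then describe $t_U$ in terms of a maximal torus.

\subsection{Companions and minimal slopes}
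\begin{theorem}[{\cite{Abe18,AE19,Ked22b,Ked20,DA20}}]\label{thm:companions}
Every irreducible overconvergent $F$-isocrystal on $X$ is a constant twist of one whose determinant has finite order. Let $V$ be irreducible with determinant of finite order.
\begin{enumerate}
\item The Frobenius polynomials of $V$ have coefficients in one number field. Their roots are units away from $p$, with absolute value one at all archimedean places.
\item For every prime $\ell$ and every embedding $\Qb\to\Qb_\ell$, these polynomials come from an irreducible lisse $\Qb_\ell$-sheaf if $\ell\ne p$, and from an irreducible overconvergent $F$-isocrystal if $\ell=p$. Every irreducible lisse sheaf with determinant of finite order arises in this way.
\item Semisimple overconvergent objects are determined by their Frobenius polynomials.
\item The Tannaka group of a finite direct sum of such objects $V$ has semisimple identity component. This component is the Tannaka group of the pullback to some connected finite \'etale cover.
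\item If $X$ is a curve, there are only countably many such $V$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{D'Addezio \cite[Section~1.2]{DA23}}]\label{thm:hull}
Let $V$ be overconvergent with constant Newton polygon. If a convergent subobject $S\subseteq V$ lies in no proper overconvergent subobject, then $S_{\min}=V_{\min}$.
\end{theorem}

For irreducible $V$, it follows that $V_{\min}$ is irreducible. It also follows that $V_{\min}$ determines $V$: apply the theorem to the graph of an isomorphism $V_{\min}\simeq V'_{\min}$. See also Tsuzuki \cite{Tsu23}.

\subsection{Reduction to connected monodromy}\label{subsec:reduction}
Let $U=S/S'$, where $S'\subseteq S$ are convergent subobjects of an overconvergent $E$. Let $\pi:X'\to X$ be a connected finite \'etale cover. Condition (d) passes to $\pi^*U$, because
\[
 L(\pi^*U\otimes N,t)=L(U\otimes\pi_*N,t).
\]
Overconvergence descends along $\pi$, because a convergent $M$ is a direct summand of $\pi_*\pi^*M$ and the restriction functor is fully faithful.

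By Theorem~\ref{thm:companions}, we may therefore assume the following through Section~\ref{sec:cancel}. The object $E$ has an overconvergent filtration with irreducible quotients $E_i(c_i)$, and the Tannaka group $G$ of $\bigoplus_iE_i$ is connected and semisimple.

Give $G$ its split $\Q$-structure. Fix a split maximal torus $T$, with root system $R$, a choice of positive roots, and Weyl group $W$. Write $\Q[T]$ for the group algebra of $X^*(T)$. For each point $y$, the semisimple part of $\Frob_y$ defines a $W$-orbit in $T(\Qb_p)$. We write $\gamma_y$ for an element of this orbit, and call it \emph{adapted} if
\[
 v(\alpha(\gamma_y))\le0\qquad\text{for every positive root }\alpha .
\]
Adapted representatives exist.

The ring $\Q[T]^W$ is generated by finitely many characters of $G$. By Theorem~\ref{thm:companions}(1), there is a number field $F_0$ such that
\[
 \chi(\gamma_y)\in F_0\qquad\text{for all }\chi\in\Q[T]^W\text{ and all }y.
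\]
Thus $\gamma_y\in T(\Qb)$, and $\Gal(\Qb/F_0)$ preserves $W\gamma_y$. The weights of the $E_i$ generate $X^*(T)$. Hence $\lambda(\gamma_y)$ has absolute value one at every archimedean place, for every $\lambda\in X^*(T)$.

\subsection{The weights of a subobject}
\begin{lemma}\label{lem:weights}
Let $M\subseteq E_i$ be a convergent subobject of rank $d$. There are weights $\lambda_1,\ldots,\lambda_d\in X^*(T)$ such that, for every $y$ and every adapted $\gamma_y$, the eigenvalues of $\Frob_y$ on $M$ are the $\lambda_a(\gamma_y)$. The weight $\delta_M=\sum_a\lambda_a$ is dominant. It vanishes only if $M=0$ or $M=E_i$.
\end{lemma}
\begin{proof}
Let $V\subseteq\bigwedge^dE_i$ be the smallest overconvergent subobject containing $\det M$. On a dense open subset, Theorem~\ref{thm:hull} gives $V_{\min}=\det M$. If $V$ were a nontrivial direct sum, the rank-one object $V_{\min}$ would lie in one summand, contrary to minimality. Since $G$ is reductive, $V$ is irreducible.

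The slope of $\det M$ is constant on $X$. Generically it is the least slope of $V$ and has multiplicity one. The same holds at every point, because neither the least slope nor the sum of the two least slopes can decrease under specialization.

Identify the fiber functor at $y$ with the forgetful functor on representations of $G$, in such a way that the semisimple part of $\Frob_y$ becomes the given adapted $\gamma_y$. Then $\gamma_y$ acts on the highest weight line of $V$ by an eigenvalue of least valuation. So this line is the fiber of $\det M$.

A subspace is determined by its Pl\"ucker line. The fiber of $M$ is therefore identified with a $T$-stable subspace $M_0$ of the representation $E_i$ that is independent of $y$ and $\gamma_y$. Take for the $\lambda_a$ the weights of $M_0$. Their sum is the highest weight of $V$. If it vanishes, $V$ is trivial, so $M_0$ is $G$-stable.
\end{proof}

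The subobjects $S'\subseteq S$ induce subobjects $S_i'(c_i)\subseteq S_i(c_i)$ of $E_i(c_i)$. Let $f_i\in\Q[T]$ be the sum of the characters attached to $S_i$ minus the sum of those attached to $S_i'$. Put
\begin{equation}\label{eq:delta}
 \delta_i=\delta_{S_i}-\delta_{S_i'},\qquad
 \delta=\sum_i\delta_i,\qquad
 f^{(m)}=\sum_ic_i^mf_i .
\end{equation}
There is a constant $c$ such that, for $y$ of level $m$ and $\gamma_y$ adapted,
\begin{equation}\label{eq:trace}
 t_U(y)=f^{(m)}(\gamma_y),\qquad t_{\det U}(y)=c^m\delta(\gamma_y).
\end{equation}
Our goal is to show that condition (d) forces $\delta=0$.

\section{Points with prescribed Galois action}\label{sec:marked}
We construct a set of points, defined by a finite \'etale cover, on which the Galois action on $\gamma_y$ is under control. Write $\Pi=\pi_1(X)$, and let $\Pi^{\geo}$ be the kernel of its map to $\Gal(\overline\F_q/\F_q)$. Let $\mathfrak g$ and $\mathfrak t$ be the Lie algebras of $G$ and $T$.

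\subsection{The \texorpdfstring{$\ell$}{l}-adic realizations}
The next lemma is known; compare \cite{Chi04,Dri18,DA20}.

\begin{lemma}\label{lem:realization}
Fix $\ell\ne p$ and an embedding $\Qb\to\Qb_\ell$. There is a continuous homomorphism $r:\Pi\to G(\Qb_\ell)$ such that the semisimple part of $r(\Frob_y)$ is conjugate to $\gamma_y$ for every $y$. The group $r(\Pi^{\geo})$ is Zariski dense, and its $\Q_\ell$-Lie algebra spans $\mathfrak g$ over $\Qb_\ell$.
\end{lemma}
\begin{proof}
Let $G_\ell$ be the monodromy group of the companion of $\bigoplus_iE_i$. By Theorem~\ref{thm:companions}(2),(3) and the Chebotarev theorem, passage to companions identifies the representation semirings of $G$ and $G_\ell$. The group $G_\ell$ is connected, since otherwise the tensor powers of some nontrivial irreducible representation would have only finitely many constituents. An isomorphism between the representation semirings of connected reductive groups comes from an isomorphism of groups \cite[Theorem~1.2]{KLV14}. This gives $r$, with dense image.

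The closure of $r(\Pi^{\geo})$ is normal with commutative quotient, so it equals $G$. The span of its Lie algebra is then an ideal of $\mathfrak g$. If this ideal missed a simple factor, $\Pi^{\geo}$ would have finite image in the corresponding adjoint group.
\end{proof}

Suppose that the embedding sends $F_0$ into $\Q_\ell$, and fix a Frobenius element $\tau\in\Gal(\Qb_\ell/\Q_\ell)$. By the Chebotarev theorem, the class of $r(g)$ lies in $(T/W)(\Q_\ell)$ for every $g\in\Pi$. Say that $g$ has \emph{type} $w\in W$ if this class has a representative $\gamma\in T(\Qb_\ell)$ such that $\tau\gamma=w^{-1}\gamma$ and the image of $\gamma$ in the adjoint torus has trivial stabilizer in $W$. The elements of type $w$ form an open subset of $\Pi$, because the fibers of an \'etale $W$-torsor over $\Q_\ell$-points are locally constant.

\begin{lemma}\label{lem:types}
Suppose that $F_0$ is large enough. Then, for every such embedding and every $w\in W$, every open subgroup of $\Pi^{\geo}$ contains an element of type $w$.
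\end{lemma}
\begin{proof}
First take any realization $r$. By Lemma~\ref{lem:realization}, its image contains the exponential of a small element whose root values are distinct. The root values of a nearby Frobenius element are distinct and close to one. So there is a point $y_0$ such that $\alpha(\gamma_{y_0})/\alpha'(\gamma_{y_0})$ is not a root of unity for distinct $\alpha,\alpha'\in R$. We require that $\gamma_{y_0}\in T(F_0)$.

Now let the embedding send $F_0$ into $\Q_\ell$, and let $\mathfrak h$ be the $\Q_\ell$-Lie algebra of $r(\Pi)$. The trace takes values in $\Q_\ell$ on the $\Q_\ell$-algebra spanned by $\Ad r(\Pi)$, and this algebra contains $\ad\mathfrak h$. So the Killing form takes values in $\Q_\ell$ on $\mathfrak h$. Since $\mathfrak h$ spans $\mathfrak g$, it is a $\Q_\ell$-form of $\mathfrak g$. Comparing dimensions shows that it is also the Lie algebra of $r(\Pi^{\geo})$.

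Let $Z_0\in\mathfrak h$ be the logarithm of a suitable power of $r(\Frob_{y_0})$. Its root values are distinct nonzero elements of $\Q_\ell$. Conjugate $r$ so that $Z_0\in\mathfrak t$. Every root space is then defined over $\Q_\ell$ in $\mathfrak h$. Thus $\mathfrak h$ is split, with Cartan subalgebra $\mathfrak t(\Q_\ell)$.

By Hilbert's Theorem~90, there is a regular $Z\in\mathfrak t$, defined over an unramified extension of $\Q_\ell$, with $\tau Z=w^{-1}Z$. Its class in $\mathfrak t/W$ is $\Q_\ell$-rational, so the Kostant section gives an element $Z'\in\mathfrak h$ conjugate to $Z$. For large $n$, the element $\exp(\ell^nZ')$ is the image of an element of the given open subgroup, and that element has type $w$.
\end{proof}

Enlarge $F_0$ as in Lemma~\ref{lem:types}, and let $F$ be the field generated over $F_0$ by the $c_i$. Replace $F_0$ by the number field $F\cap\Qb$. Then
\[
 \Gamma:=\Gal(\Qb F/F)=\Gal(\Qb/F_0).
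\]
The fields $F_0$ and $F$ are fixed from now on.

\subsection{Marked points}
\begin{proposition}\label{prop:marked}
There are elements $\tau_w\in\Gamma$, indexed by $w\in W$, and an open and closed conjugation-invariant subset $\Omega\subseteq\Pi$ with the following properties. Call $y$ \emph{marked} if $\Frob_y\in\Omega$.
\begin{enumerate}
\item If $y$ is marked, the image of $\gamma_y$ in the adjoint torus has trivial stabilizer in $W$.
\item If $y$ is marked, the homomorphism $\theta_y:\Gamma\to W$ defined by $\tau\gamma_y=\theta_y(\tau)^{-1}\gamma_y$ is surjective, and $\theta_y(\tau_w)$ is conjugate to $w$ for every $w$.
\item Let $\mathscr V\subseteq\Q[T]^W$ be a finite-dimensional subspace. There is an integer $m_0\ge1$ such that, for every multiple $m$ of $m_0$, no nonzero element of $\mathscr V\otimes\Qb_p$ vanishes at $\gamma_y$ for all marked $y$ of level $m$.
\end{enumerate}
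\end{proposition}
\begin{proof}
Choose distinct primes $\ell_w\ne p$ that split completely in $F_0$. Choose embeddings $\Qb\to\Qb_{\ell_w}$, realizations $r_w$, and Frobenius elements $\tau_w$. Some open subgroup of $\Pi^{\geo}$ has pro-$\ell_w$ image under every $r_w$. It surjects onto the product of these images, since the primes are distinct.

By Lemma~\ref{lem:types}, some element of $\Pi^{\geo}$ has type $w$ for $r_w$, simultaneously for all $w$. Let $\Omega$ be an open and closed invariant neighborhood of this element on which the same holds. This gives (1) and the last assertion of (2). A subgroup of a finite group that meets every conjugacy class is the whole group, so $\theta_y$ is surjective.

For (3), let $\chi_1,\ldots,\chi_n$ be a basis of $\mathscr V$, and let $r$ be one of the $r_w$. The set $r(\Omega\cap\Pi^{\geo})$ is Zariski dense in the connected group $G$. So there are $g_b\in\Omega\cap\Pi^{\geo}$ with $\det(\chi_a(r(g_b)))\ne0$. This condition is open in the $g_b$. By the Chebotarev theorem, for every sufficiently divisible $m$ there are marked points $y_b$ of level $m$ such that the algebraic number $\det(\chi_a(\gamma_{y_b}))$ is nonzero.
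\end{proof}

\subsection{Root values in a given number field}
\begin{lemma}\label{lem:bounded}
For every $D$ there is $B$ with the following property. For every number field $K\subseteq\Qb$ of degree at most $D$ and every $m$, at most $B$ elements of $K$ have the form $\alpha(\gamma_y)$ with $\alpha\in R$ and $y$ of level $m$.
\end{lemma}
\begin{proof}
These elements are Frobenius eigenvalues of the $F$-isocrystal attached to $\mathfrak g$. This object has finitely many $p$-adic companions, and each has finitely many Newton polygons. So there is a finite set $\Sigma\subset\Q$ such that $v(\iota\alpha(\gamma_y))\in m\Sigma$ for every embedding $\iota:\Qb\to\Qb_p$. This leaves at most $|\Sigma|^D$ possibilities for the valuations at the places of $K$ above $p$. By Theorem~\ref{thm:companions}(1), two such elements with the same valuations differ by a root of unity in $K$. The number of these roots of unity is bounded in terms of $D$.
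\end{proof}

\section{Absence of cancellation}\label{sec:cancel}
We now choose finitely many twists and show that their coefficients cannot all lie in a finitely generated field. The order of the choices matters, since that field depends on the twists.

\subsection{Vanishing of the determinant weight}
\begin{proposition}\label{prop:main}
If $U$ satisfies condition \textup{(d)} of Theorem~\ref{thm:A}, then the weight $\delta$ of \eqref{eq:delta} is zero.
\end{proposition}
\begin{proof}
Suppose that $\delta\ne0$. Choose an irreducible component $R_1\subseteq R$ such that the projection of $\delta$ to $\Q R_1$ is nonzero. Write $W=W_1\times W'$, where $W_1$ is the Weyl group of $R_1$. The representation $\rho=\Q R_1$ of $W$ is absolutely irreducible and has kernel $W'$. Let $e\in\Q[W]$ be its central idempotent, and put
\[
 \varphi_m=e f^{(m)}\in F[T].
\]
This function is $W'$-invariant.

Let $T_1$ be the quotient of $T$ with character group $\Z R_1$, and write $\bar\gamma$ for the image of $\gamma$ in $T_1$. For a number field $K$, put
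\[
 Z_m(K)=T_1(K)\cap\bigcup_{y\in X(\F_{q^m})}W_1\bar\gamma_y .
\]
By Lemma~\ref{lem:bounded}, the size of $Z_m(K)$ is bounded in terms of $[K:\Q]$ alone. Let $J$ be such a bound for the fields $K\supseteq F_0$ with $[K:F_0]\le|W_1|$.

\smallskip\noindent\emph{The twists.}
Let $\Lambda\subset X^*(T)$ be a finite $W$-stable set containing every weight that occurs in some $f_i$. Consider the span of the characters $\beta-\lambda$, where $\lambda\in\Lambda$ and $\beta$ is a sum of at most $J$ roots. Let $\mathscr V\subset\Q[T]^W$ be its space of $W$-invariants.

For $\chi\in\mathscr V$, the function $y\mapsto\chi(\gamma_y)$ is a linear combination of trace functions of overconvergent objects. So is the indicator function of the marked points, since it is a class function on a finite quotient of $\Pi$. Apply condition (d) to the finitely many tensor products involved. It shows that all the sums
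\begin{equation}\label{eq:sums}
 \sum_{y\text{ marked of level }m}\chi(\gamma_y)\,t_U(y),\qquad \chi\in\mathscr V,\quad m\ge1,
\end{equation}
lie in one finitely generated field. They also lie in $\Qb F$. Hence they lie in $K_0F$ for some finite Galois extension $K_0/F_0$.

\smallskip\noindent\emph{A point with a new field.}
The differential at the identity is a $W$-equivariant map $F[T]\to X^*(T)\otimes F$. It sends $\varphi_m$ to the projection of $\sum_ic_i^m\delta_i$ to $\Q R_1\otimes F$. This exponential sum in $m$ is nonzero at $m=0$. By the Vandermonde determinant, it is nonzero at infinitely many multiples of any positive integer. For these $m$ we have $\varphi_m\ne0$.

Fix $\alpha\in R_1$, and for such $m$ put
\[
 \psi_m=\varphi_m\prod_{\zeta\in Z_m(K_0)}\bigl(\alpha-\alpha(\zeta)\bigr)\ne0 .
\]
The invariant functions $\prod_{w\in W}w\psi_m$ are nonzero and lie in a finite-dimensional space independent of $m$. By Proposition~\ref{prop:marked}(3), there are a level $m$ and a marked point $z$ of level $m$ such that, with $\gamma_z$ adapted,
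\begin{equation}\label{eq:goodpoint}
 \varphi_m(\gamma_z)\ne0,\qquad \bar\gamma_z\notin T_1(K_0).
\end{equation}
Put $\rho_z=\rho\circ\theta_z$. This is an irreducible representation of $\Gamma$. Let $K$ be the fixed field of its kernel. Then $[K:F_0]=|W_1|$ and $\bar\gamma_z\in T_1(K)$. By \eqref{eq:goodpoint}, $\rho_z$ does not factor through $\Gal(K_0/F_0)$. The projector $e_z$ onto the $\rho_z$-isotypic part of $\Qb F$ therefore kills the sums \eqref{eq:sums}.

\smallskip\noindent\emph{Projection of the terms.}
Let $y$ be marked of level $m$, with $\gamma_y$ adapted. By \eqref{eq:trace},
\[
 \tau(t_U(y))=\bigl(\theta_y(\tau)f^{(m)}\bigr)(\gamma_y)\qquad(\tau\in\Gamma).
\]
So $e_zt_U(y)=0$ unless $\rho_z=\rho'\circ\theta_y$ for some representation $\rho'$ of $W$. Let $\mathscr C$ be the set of marked $y$ of level $m$ for which $\rho'$ exists. It contains $z$.

For $y\in\mathscr C$, evaluate characters at $\tau_w$. Proposition~\ref{prop:marked}(2), applied to both $y$ and $z$, gives
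\[
 \tr\rho'(w)=\tr\rho_z(\tau_w)=\tr\rho(w)\qquad(w\in W).
\]
Hence $\rho'\simeq\rho$. It follows that $e_zt_U(y)=\varphi_m(\gamma_y)$ and that $W_1\bar\gamma_y\subseteq Z_m(K)$. The values $\chi(\gamma_y)$ lie in $F_0$ for $\chi\in\mathscr V$. Applying $e_z$ to \eqref{eq:sums} and then extending scalars, we obtain
\begin{equation}\label{eq:relation}
 \sum_{y\in\mathscr C}\chi(\gamma_y)\varphi_m(\gamma_y)=0
 \qquad\text{for all }\chi\in\mathscr V\otimes\Qb_p .
\end{equation}
This holds for every choice of adapted representatives.

\smallskip\noindent\emph{Positivity.}
Let $\mathscr C_0\subseteq\mathscr C$ consist of the points with $\bar\gamma_y\in W_1\bar\gamma_z$. For these points, translate $\gamma_y$ by $W_1$ so that $\bar\gamma_y=\bar\gamma_z$. The translate is still adapted: its root values on $R_1$ are those of $\gamma_z$, and its other root values are unchanged.

The roots in $R_1$ separate the points of $T_1$. So there is a polynomial $Q$ of degree at most $J$ in these roots that equals one at $\bar\gamma_z$ and vanishes on the rest of $Z_m(K)$. Fix an isomorphism $\Qb_p\simeq\mathbb C$. Write $\varphi_m=\sum_\lambda a_\lambda\lambda$ as a linear combination of characters, and put
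\[
 \varphi_m^*=\sum_\lambda\overline{a_\lambda}\,\lambda^{-1},\qquad
 \chi=\sum_{u\in W_1}u(Q\varphi_m^*).
\]
Both $Q$ and $\varphi_m^*$ are $W'$-invariant, so $\chi\in\mathscr V\otimes\Qb_p$.

For $y\in\mathscr C\setminus\mathscr C_0$ we have $\chi(\gamma_y)=0$. For $y\in\mathscr C_0$, only $u=1$ contributes, by Proposition~\ref{prop:marked}(1). Since $|\lambda(\gamma_y)|=1$ for all $\lambda$, we get $\chi(\gamma_y)=\overline{\varphi_m(\gamma_y)}$. Thus \eqref{eq:relation} reads
\[
 \sum_{y\in\mathscr C_0}|\varphi_m(\gamma_y)|^2=0 .
\]
As $z\in\mathscr C_0$, this contradicts \eqref{eq:goodpoint}.
\end{proof}

\section{Deformations of rank-one objects}\label{sec:deform}
This section prepares the proof of Theorem~\ref{thm:C}. It is independent of Sections~\ref{sec:marked} and~\ref{sec:cancel}. We work on the affine line over $\F_p$, with coordinate $x$ and Frobenius lift $x\mapsto x^p$.

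\subsection{The family and its twists}\label{subsec:family}
Let $\mathscr U=p^2\Z_p\langle x\rangle$, an open subset of the Tate algebra $\Q_p\langle x\rangle$. For $h\in\mathscr U$, let $\LL_h$ be the unit-root $F$-isocrystal on $\mathbb A^1$ whose Frobenius is $\exp(h)$. For a closed point $z$, put $h(z)=\sum_yh([y])$. Here $y$ runs over the geometric points above $z$, and $[y]$ is the Teichm\"uller lift. The Frobenius eigenvalue of $\LL_h$ at $z$ is $\exp(h(z))$.

Consider irreducible overconvergent objects on dense open subsets of $\mathbb G_m$. Identify two of them if they agree up to constant twist on a smaller open subset. By Theorem~\ref{thm:companions}(5), there are countably many classes. For such an $N$, the constants $c$ with $N(c)\simeq N$ form a finite group $\mu_{e_N}$. In particular, $t_N$ vanishes at levels not divisible by $e_N$.

We choose a set $\NN$ of representatives that is stable under $\Gal(\Qb_p/\Q_p)$. This is possible by Hilbert's Theorem~90. Indeed, the members of a class form a torsor under $\Qb_p^\times/\mu_{e_N}\simeq\Qb_p^\times$, so one of them is fixed by the stabilizer of the class. For $N\in\NN$, fix a dense open subset $X_N\subseteq\mathbb G_m$ on which $N$ is defined and has constant Newton polygon, using the same subset for conjugate objects. Let $s_N$ be the least slope of $N$, and let $K_N$ be the fixed field of its stabilizer.

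Let $\TT_N$ be the $\Q_p$-Banach space of series
\[
 \sum_{m\ge1,\ e_N\mid m}a_mt^m,\qquad a_m\in K_N,\qquad |a_m|p^{ms_N}\to0,
\]
with norm $\max_m|a_m|p^{ms_N}$. For $k\in\Z\setminus\{0\}$, put
\[
 \Psi_{k,N}(h)=L\bigl((\LL_h^{\otimes k}\otimes N)|_{X_N},t\bigr)-1 .
\]

Call $h$ \emph{general} if, for all $k\ne0$ and all $N,N'\in\NN$, the object $\LL_h^{\otimes k}\otimes N_{\min}$ is not generically a constant twist of $N'_{\min}$. Put $\eta(h)=h(1)-h(0)$. If the condition fails for a triple $(k,N,N')$, taking determinants shows that this triple determines $\eta(h)$. So $h$ is general whenever $\eta(h)$ avoids a certain countable set.

\subsection{Polynomial models}
In the next two lemmas, $\OO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$. For a square matrix $A$ over $\OO[x^{\pm1}]$, write
\[
 A_m(x)=A(x^{p^{m-1}})\cdots A(x^p)A(x).
\]

\begin{lemma}\label{lem:model}
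Let $M$ be a convergent $F$-isocrystal on a dense open subset $X'\subseteq\mathbb G_m$, with constant Newton polygon and nonnegative slopes. For every $n$ there is a matrix $A$ over $\OO[x^{\pm1}]$ with the following property. For $y\in\F_{p^m}^\times$, the polynomial $\det(1-tA_m([y]))$ is congruent modulo $p^n$ to $\det(1-t\Frob_y\mid M)$ if $y\in X'$, and equals one otherwise.
\end{lemma}
\begin{proof}
Let $\Delta\in\Z_p[x]$ be the monic polynomial whose roots are the Teichm\"uller lifts of the points of $\mathbb G_m\setminus X'$. Each graded piece of the slope filtration is a unit-root object twisted by an element of $\OO$. So it has a free Frobenius-stable lattice over the completion of $\OO[x^{\pm1},\Delta^{-1}]$. Rescaling these lattices makes the whole Frobenius matrix of $M$ integral. Modulo $p^n$, its transpose has the form $\Delta^{-a}A'$, with $A'$ over $\OO[x^{\pm1}]$.

Choose a multiple $b$ of $p^n$ with $(p-1)b>a$, and put $A=\Delta^{(p-1)b-a}A'$. This matrix vanishes at the removed points. At the other points, use the congruence
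\[
 \Delta(x)^{(p-1)b}\equiv\bigl(\Delta(x^p)/\Delta(x)\bigr)^b\pmod{p^n}.
\]
The product of its right side over a Frobenius orbit is one.
\end{proof}

Let $\Theta$ be the Dwork operator of $A$. It multiplies a column vector by $A$, and then sends $\sum_ab_ax^a$ to $\sum_ab_{pa}x^a$. Suppose that the exponents occurring in $A$ lie in $[-D,D]$. Let $P$ be the finite free $\OO$-module of vectors with exponents in $[-D-2,D+2]$. The following is Dwork's trace formula \cite{Dwo60}.

\begin{lemma}\label{lem:dwork}
Let $g\in\OO[x]$ have degree less than $p^m$. Then $\Theta^m\circ g$ preserves $P$, and
\[
 \sum_{y\in\F_{p^m}^\times}g([y])\tr A_m([y])=(p^m-1)\tr(\Theta^m\circ g\mid P).
\]
\end{lemma}
\begin{proof}
The operator multiplies by $gA_m$ and then extracts the exponents divisible by $p^m$. By orthogonality of characters, the left side is $p^m-1$ times the sum of its diagonal entries in the monomial basis. A monomial of exponent $a$ is sent to exponents of absolute value less than $1+D+(|a|-D)/p^m$. So $P$ is preserved, and the diagonal entries outside $P$ vanish.
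\end{proof}

\begin{lemma}\label{lem:smooth}
The map $\Psi_{k,N}$ sends $\mathscr U$ to $\TT_N$. It is strictly differentiable, with continuous derivative. Writing $M=(\LL_h^{\otimes k}\otimes N)|_{X_N}$, its derivative at $h$ is
\begin{equation}\label{eq:derivative}
 g\longmapsto k\,L(M,t)\sum_{m\ge1}S_m(M,g)t^m,\qquad
 S_m(M,g)=\sum_{y\in X_N(\F_{p^m})}g([y])\,t_M(y).
\end{equation}
\end{lemma}
\begin{proof}
After extending scalars and rescaling $t$, we may suppose that $s_N=0$. By Lemma~\ref{lem:model}, and Lemma~\ref{lem:dwork} with $g=1$, the series $L(M,t)$ is congruent modulo $p^n$ to
\[
 \det(1-t\Theta\mid P)/\det(1-pt\Theta\mid P)\in\OO\langle t\rangle .
\]
As $n$ is arbitrary, $L(M,t)\in\OO\langle t\rangle$.

Expand the Euler product. The coefficient of $t^m$ is $\sum_Ca_C\exp(kh(C))$, where $C$ runs over the effective divisors of degree $m$. Here $a_C\in\OO$ is independent of $h$, and $h\mapsto h(C)$ is a linear form of norm at most one. For $a,b,c\in p^2\Z_p$ we have
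\[
 |\exp a-\exp b-(a-b)\exp c|\le p\,|a-b|\max\{|a-c|,|b-c|\}.
\]
This estimate is uniform in $C$, and it proves the differentiability assertions. Formula \eqref{eq:derivative} follows by differentiating $\log L(M,t)$, since $t_M(y)=t_M(y^p)$.
\end{proof}

\subsection{Uniform independence of traces}\label{subsec:independence}
Fix a general $h$ and finitely many distinct pairs $(k_j,N_j)$, with $k_j\ne0$ and $N_j\in\NN$. Put $e_j=e_{N_j}$. Let $M_j$ be a constant twist of $(\LL_h^{\otimes k_j}\otimes N_j)|_{X_{N_j}}$ with least slope zero. Take $\OO$ large enough for all the $M_j$, and put $X'=\bigcap_jX_{N_j}$.

\begin{lemma}\label{lem:independence}
There are $c$ and $m_1$ with the following property. For $m\ge m_1$, let $z$ run over the closed points of $X'$ of degree $m$. Then the vectors $(t_{M_j}(z))_{j:\,e_j\mid m}$ generate an $\OO$-module containing $\bigoplus_{j:\,e_j\mid m}p^c\OO$.
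\end{lemma}
\begin{proof}
Let $\rho_j$ be the representation of $\pi_1(X')$ attached to $(M_j)_{\min}$. By Theorem~\ref{thm:hull} and the generality of $h$, the $\rho_j$ are irreducible, and no two are constant twists of each other. Their restrictions to the geometric fundamental group are therefore semisimple, and no two share a constituent.

The arithmetic quotient of $\pi_1(X')$ is procyclic. By Clifford theory, the restriction of $\rho_j$ is a sum of some number $e$ of distinct irreducible representations, permuted cyclically by Frobenius. Twisting by $\mu_e$ then preserves $\rho_j$. It also preserves $N_j$, which is determined by its minimal slope part. Hence $e\mid e_j$.

Let $\sigma\in\pi_1(X')$ have degree $a\in\widehat\Z$, and suppose that $e_j\mid a$. Then $\sigma$ preserves every geometric constituent of $\rho_j$. By the density theorem for semisimple modules, some element of the geometric group algebra acts as $\rho_j(\sigma)^{-1}$ on $\rho_j$ and as zero on the other representations. So the functions $\tr\rho_j$ with $e_j\mid a$ are linearly independent on the elements of degree $a$.

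Choose finitely many elements of degree $a$ whose trace vectors generate a module containing $\bigoplus_{j:\,e_j\mid a}p^{c_a}\OO$, for some $c_a$. Let $m$ be a large integer in a small neighborhood of $a$. By the Chebotarev theorem, closed points of degree $m$ realize these vectors modulo $p^{c_a+1}$. At such points $t_{M_j}$ and $\tr\rho_j$ agree modulo $p^{c_a+1}$, since the remaining slopes are positive. Nakayama's lemma gives the assertion for these $m$. Finitely many such neighborhoods cover $\widehat\Z$.
\end{proof}

\subsection{The cokernel of the derivative}
\begin{proposition}\label{prop:cokernel}
Let $h$ be general. Take finitely many pairs $(k,N)$ in distinct Galois orbits. The derivative at $h$ of $(\Psi_{k,N}):\mathscr U\to\bigoplus\TT_N$ has finite-dimensional cokernel.
\end{proposition}
\begin{proof}
We may extend scalars from $\Q_p$ to a large finite Galois extension, with ring of integers $\OO$. The summand of $(k,N)$ then splits into one summand for each conjugate of $N$. Rescale the variable in each summand, and discard the nonzero factors $k$. In the notation of Section~\ref{subsec:independence}, the derivative becomes
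\[
 \partial:\OO\langle x\rangle[1/p]\longrightarrow\TT^\circ[1/p],\qquad
 \partial(g)=\Bigl(L(M_j,t)\sum_mS_m(M_j,g)t^m\Bigr)_j,
\]
where $\TT^\circ=\bigoplus_jt^{e_j}\OO\langle t^{e_j}\rangle$.

Take $c$ and $m_1$ from Lemma~\ref{lem:independence}. Let $\mathscr M_n$ be the group of families $(b_{m,j})$ in $p^c\OO/p^{c+1}\OO$ supported on the pairs with $m_1\le m\le n$ and $e_j\mid m$. Put $\mathscr M=\bigcup_n\mathscr M_n$. Let $\mathscr H\subseteq\mathscr M$ consist of the families for which some $g\in\OO[x]$ satisfies
\[
 S_m(M_j,g)\equiv b_{m,j}\pmod{p^{c+1}}\qquad\text{for all }m\ge1\text{ and all }j .
\]
We claim that $\mathscr H$ has finite index in $\mathscr M$.

\smallskip\noindent\emph{Levels at most $n$.}
By the Chinese remainder theorem and the surjectivity of unramified traces, a polynomial $g\in\OO[x]$ of degree less than $p^{n+1}$ can be given arbitrary values $g(z)\in\OO$ at the closed points of degree at most $n$. The sum $S_m(M_j,g)$ involves only the values at points of degree dividing $m$. A point $z$ of degree $m$ contributes $g(z)t_{M_j}(z)$.

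Set the values in degrees below $m_1$ equal to zero, and choose the others in order of increasing degree, using Lemma~\ref{lem:independence}. In this way every element of $\mathscr M_n$ is realized at all levels $m\le n$.

\smallskip\noindent\emph{Levels greater than $n$.}
Choose models of the $M_j$ modulo $p^{c+1}$ by Lemma~\ref{lem:model}, with operators $\Theta_j$ and modules $P_j$. They do not depend on $n$. On polynomials of degree less than $p^{n+1}$, consider the additive map
\[
 g\longmapsto(\Theta_j^{n+1}\circ g)_j\in\bigoplus_j\End(P_j/p^{c+1}P_j).
\]
Its target is finite, of some order $B$ independent of $n$. If $g$ lies in its kernel, Lemma~\ref{lem:dwork} gives $S_m(M_j,g)\equiv0$ for all $m>n$. Therefore $[\mathscr M_n:\mathscr H\cap\mathscr M_n]\le B$ for every $n$. This proves the claim.

\smallskip\noindent\emph{Conclusion.}
Division by $p^c$ identifies $\mathscr H$ with a subgroup of finite index in $\TT^\circ/p\TT^\circ$. Multiplication by $(L(M_j,t))_j$ has finite cokernel on $\TT^\circ/p\TT^\circ$, because each $L(M_j,t)$ reduces to a nonzero polynomial over the residue field. Hence
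\[
 \bigl(\partial(p^{-c}\OO\langle x\rangle)\cap\TT^\circ\bigr)+p\TT^\circ
\]
has finite index in $\TT^\circ$. By successive approximation, $\TT^\circ$ lies in the sum of $\partial(p^{-c}\OO\langle x\rangle)$ and the $\Z_p$-span of finitely many coset representatives.
\end{proof}

\section{Assembly of the main theorems}\label{sec:assembly}
\subsection{Differential equations and coefficient fields}
We include the proof of the following classical fact.

\begin{lemma}\label{lem:hurwitz}
The coefficients of a differentially algebraic series $u\in\Qb_p[[t]]$ lie in a finitely generated field.
\end{lemma}
\begin{proof}
Choose an equation $P(t,u,\ldots,u^{(n)})=0$ of least total degree in $u$ and its derivatives. Its linearization at $u$ is a nonzero linear differential operator. This operator sends $t^m$ to $I(m)t^{m+s}+O(t^{m+s+1})$, for a fixed integer $s$ and a nonzero polynomial $I$. If a second solution differs from $u$ by a series of order $m$, the nonlinear terms have order at least $2(m-n)$. For large $m$ they cannot cancel the leading linear term. So $u$ is determined among the solutions by finitely many coefficients.

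Let $F_1$ be generated by these coefficients and those of $P$. Every automorphism of $\Qb_p$ over $F_1$ fixes $u$. Hence $u\in F_1[[t]]$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}
For any convergent $U$, (a) implies (b) by \cite{ELS93,Ked06}, and (b) implies (c). Lemma~\ref{lem:hurwitz} shows that (c) implies (d). Now let $U=S/S'$ be a subquotient of an overconvergent $E$, and assume (d). Make the reduction of Section~\ref{subsec:reduction}. Proposition~\ref{prop:main} gives $\delta=0$.

By \eqref{eq:trace}, a constant twist of $\det U$ has Frobenius eigenvalue one at every point. It is unit-root, and its character is trivial by the Chebotarev theorem. So $\det U$ is overconvergent, which proves Theorem~\ref{thm:B}.

For Theorem~\ref{thm:A}, write $U=M$ or $U=E/M$, with $M\subseteq E$ convergent. Let $M_i\subseteq E_i$ be the induced subobjects. Then $\delta=\pm\sum_i\delta_{M_i}$, and every term is dominant. So every term vanishes, and Lemma~\ref{lem:weights} shows that each $M_i$ is zero or $E_i$.

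Consequently $E$ has a convergent filtration, with $M$ as one step, whose graded pieces are overconvergent. As observed in \cite[Section~4]{GKU22}, such a filtration is overconvergent: the inclusion of the first step is a morphism of overconvergent objects by full faithfulness, and one continues in the quotient. Thus $M$ and $E/M$ are overconvergent. \qed

\begin{corollary}\label{cor:dwork}
Let $E$ be an irreducible overconvergent $F$-isocrystal with constant Newton polygon. Let $U$ be a graded piece of its slope filtration whose slope differs from the average slope of $E$. Then $L(U\otimes N,t)$ is not differentially algebraic for some overconvergent $N$.
\end{corollary}
\begin{proof}
Twist $E$ so that its determinant has finite order. Its average slope is then zero, and all the $c_i$ may be taken to be one. Now $\delta(\gamma_y)=t_{\det U}(y)$ has nonzero valuation, so $\delta\ne0$. Apply Proposition~\ref{prop:main} and Lemma~\ref{lem:hurwitz}.
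\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
We use three consequences of the open mapping theorem for $\Q_p$-Banach spaces. A continuous linear map with finite-dimensional cokernel has closed image. Surjectivity is an open condition on continuous linear maps. A strictly differentiable map whose derivative at a point is surjective sends neighborhoods of that point onto neighborhoods of its image, by successive approximation.

\smallskip\noindent\emph{The affine line.}
Enumerate representatives of the Galois orbits of pairs $(k,N)$ with $k\ne0$ and $N\in\NN$. Write $\Psi_i:\mathscr U\to\TT_i$, for $i\ge1$, for the corresponding maps. Let $[\,\cdot\,]_{\ge d}$ be the projection onto the terms of degree at least $d$. Choose $h_0\in\mathscr U$ with $\eta(h_0)$ outside the countable set of Section~\ref{subsec:family}.

We construct integers $d_n$ and elements $h_n\in\mathscr U$, with $\|h_n-h_{n-1}\|\le p^{-n}$, such that the map
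\[
 \Phi_n(h)=\bigl(\eta(h)-\eta(h_0),\ [\Psi_1(h)]_{\ge d_1},\ \ldots,\ [\Psi_n(h)]_{\ge d_n}\bigr)
 \in\Q_p\oplus\bigoplus_{i\le n}[\TT_i]_{\ge d_i}
\]
vanishes at $h_n$ and has surjective derivative there. For $n=0$ this holds.

Suppose that it holds for $n$. Then $h_n$ is general. By Proposition~\ref{prop:cokernel}, the derivative of $(\Phi_n,\Psi_{n+1})$ at $h_n$ has closed image of finite codimension. This image meets the summand $\TT_{n+1}$ in a closed subspace of finite codimension. Polynomials are dense in $\TT_{n+1}$, so this subspace and the polynomials of degree less than some $d$ together span $\TT_{n+1}$. Therefore
\[
 \Phi'=\bigl(\Phi_n,[\Psi_{n+1}]_{\ge d}\bigr)
\]
has surjective derivative at $h_n$, and hence at all nearby points.

Every neighborhood of $\Phi'(h_n)$ contains a pair $(0,u)$ with $u$ a polynomial. So there is $h_{n+1}$, as close to $h_n$ as we wish, such that $\Phi_n(h_{n+1})=0$ and $\Psi_{n+1}(h_{n+1})$ is a polynomial. Take $d_{n+1}$ larger than both $d$ and the degree of this polynomial. This completes the induction.

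The limit $h$ of the $h_n$ satisfies $\Phi_n(h)=0$ for every $n$. So $h$ is general, and every $\Psi_i(h)$ is a polynomial. Rationality of $L(\LL_h^{\otimes k}\otimes N,t)$ is preserved by Galois conjugation of $N$, by constant twists, and by extensions. It is also unaffected by adding or removing finitely many Euler factors. Hence this series is rational for every $k\ne0$ and every overconvergent $N$ on a dense open subset of $\mathbb A^1$. For $k=0$ it is rational by \cite{ELS93,Ked06}.

\smallskip\noindent\emph{General varieties.}
Choose a dominant morphism $X\to\mathbb A^1_{\F_p}$, and let $\LL$ be the pullback of $\LL_h$. Since $h$ is general, the character of $\LL_h$ is geometrically nontrivial. Its values lie in the torsion-free group $1+p^2\Z_p$, so its geometric monodromy is infinite. The same holds for every nonzero power of $\LL$, because the image of the geometric fundamental group of $X$ in that of $\mathbb A^1$ is open. A rank-one overconvergent object has finite geometric monodromy by Theorem~\ref{thm:companions}. This proves (1).

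For (2), regard $Y$ as a variety over $\F_p$, which replaces $t$ by a power of $t$. Let $a:Y\to\mathbb A^1$ be the composite morphism. We may suppose that $Y$ is connected and that $N$ is irreducible with determinant of finite order. Fix $\Qb_\ell\simeq\Qb_p$, and let $N_\ell$ be the companion of $N$.

On a dense open subset $X'\subseteq\mathbb A^1$, the sheaves $R^ia_!N_\ell$ are lisse. Apply Theorem~\ref{thm:companions}(2) to constant twists of their constituents. This gives overconvergent objects $N_i$ on $X'$ with the same Frobenius polynomials. By the Grothendieck trace formula, the points of $Y$ above $X'$ contribute
\[
 \prod_iL(\LL_h^{\otimes k}\otimes N_i,t)^{(-1)^i}
\]
to the $L$-function, and this product is rational. On each of the finitely many remaining fibers, the pullback of $\LL_h$ is constant, so these fibers also contribute rational functions. \qed

\subsection{Scope of the results}
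The twist that detects the failure of overconvergence is built from $E$ and from finite \'etale covers. The proof locates it in a finite list, and does not show that the trivial twist works.

The argument also leaves open the subquotients with overconvergent determinant, such as the middle slope part of a self-dual object. One may ask whether condition (b) forces the trace function of such an object to be a linear combination of overconvergent trace functions. Our proof uses that the reflection representation of $W_1$ is faithful, so that the field $K$ confines $\bar\gamma_y$ to a set of bounded size. For representations of $W_1$ that are not faithful, we have no such bound.

\end{document}
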